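\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\ve}{\varepsilon}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title{On the linearity of even Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Artin groups all of whose finite labels are even are considered. We prove that every finitely generated group of this kind has a faithful finite-dimensional complex representation. There is no restriction on the defining graph or on the dimension of the group. The representation is assembled from matrices of Fox derivatives by induction on the number of generators. As an application, even Artin groups are virtually residually $p$ for almost all primes $p$, satisfy the Tits alternative and contain no poison group in the sense of Formanek and Procesi.
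\end{abstract}

\maketitle

\section{Introduction}

\subsection{Artin groups}
Let $S$ be a finite set, and let a label $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ be given for every two distinct elements of $S$. The {\it Artin group} $A$ is generated by $S$ subject to the relations
$$
\underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}},\qquad m_{st}<\infty .
$$
It is called {\it even} if all finite labels are even.

For $X\subset S$ we denote by $A_X$ the subgroup generated by $X$, and put $A^X=A_{S\setminus X}$, $A^x=A^{\{x\}}$. If $A$ is even, then killing the generators outside $X$ retracts $A$ onto $A_X$. Hence $A_X$ is the even Artin group on $X$, and $A_X\cap A_Y=A_{X\cap Y}$. Generators $s,t$ with $m_{st}>2$ are called {\it neighbours}. We write $N(s)$ for the set of neighbours of $s$, and $C(s)=\{t\ne s\mid m_{st}=2\}$.

\subsection{The linearity problem}
It is a long-standing question whether Artin groups are linear (see, for example, \cite[Problem 2]{Q}). The answer is positive for braid groups by S.~Bigelow \cite{Big} and D.~Krammer \cite{Kr}, and for all groups of spherical type by A.~Cohen, D.~Wales \cite{CW} and F.~Digne \cite{Di}. Outside the spherical case this construction gives representations of infinite dimension \cite{Pa}. Right-angled Artin groups are linear by S.~Humphries \cite{Hu} (see also \cite{HW}), and therefore so are the Artin groups which are virtually special. Every Artin group has a Burau representation, but it is unfaithful in general \cite{BQ}.

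\subsection{Even Artin groups}
For even Artin groups the literature deals mostly with residual finiteness, which is weaker than linearity. It was proved for triangle-free defining graphs by R.~Blasco-Garc\'{\i}a, A.~Juh\'asz and L.~Paris \cite{BJP}, and for groups of FC type by Blasco-Garc\'{\i}a, C.~Mart\'{\i}nez-P\'erez and Paris \cite{BMP}. K.~Jankiewicz and K.~Schreve \cite{JS} proved it for defining graphs without $4$-cliques. Related results on two-dimensional groups are in \cite{Ja} and \cite{Go}.

Several of these proofs go through splittings or poly-free structures. Such a structure does not by itself give linearity: the poison group of E.~Formanek and C.~Procesi \cite{FP} has the form $F_3\rtimes F_2$ and is residually finite, but is not linear (see \cite{BM}).

In this paper we show that {\it all even Artin groups are linear} (Theorem \ref{main}). This solves the linearity problem for the even class. Groups with odd labels are not covered.

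\subsection{Fox derivatives}
V.~Bardakov and R.~Mikhailov \cite{BM} distinguished two poly-free groups by evaluating Fox derivatives in a ring of Laurent polynomials. Fox derivatives also appear here, where they distinguish the elements of one group. The derivatives are evaluated in a representation of Burau type with matrix coefficients, and we prove that their leading terms in a suitable variable do not vanish.

Several ingredients are borrowed. The building block is the two-dimensional representation of a dihedral Hecke algebra with unequal parameters \cite{CIK}; compare \cite{LX} for the faithfulness of the dihedral Burau representation. The variable is introduced by bending, as in \cite{Sh} and \cite{JM}. Lemma \ref{domain} is a form of Amitsur's theorem on generic matrices \cite{Am}, used in a similar way in \cite{IQS}. The substitution at the end of Section 4 is of the kind used in testing polynomial identities \cite{AJMR}.

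\section{Representations defined by Fox derivatives}

From now on $A$ is an even Artin group.

\subsection{Systems}
Our coefficients are Laurent polynomials over $\C$ in finitely many indeterminates. New indeterminates are adjoined when needed. Consider the following data:
\begin{itemize}
\item for each $s\in S$, a free module $V_s$ with a finite basis, and a diagonal operator $\Lambda_s$ on $V_s$ whose entries are squares of indeterminates;
\item for $s\neq t$, a linear map $G_{st}:V_t\to V_s$, which is zero if $m_{st}=2$.
\end{itemize}
Put $V=\bigoplus V_s$. Given a vector $f\in V$, called the {\it source}, let $s$ act on $\alpha\in V$ by
\begin{equation}\label{act}
s:\left\{\begin{array}{ll}
\alpha_s\longmapsto \Lambda_s\alpha_s+\sum_{t\neq s}G_{st}\alpha_t+f_s,&\\
\alpha_t\longmapsto\alpha_t&\mbox{if } t\neq s.
\end{array}\right.
\end{equation}
The data form a {\it system} if (\ref{act}) defines a left action of $A$ for every $f$. In this case
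$$
h\alpha=\rho(h)\alpha+M(h)f,\qquad M(gh)=M(g)+\rho(g)M(h).
$$
Thus the block $M_{yx}(h):V_x\to V_y$ is the $(y,x)$ block of the Fox derivative $\rho(\partial h/\partial x)$. For $X,Y\subset S$ the block $M_{YX}(h)$ depends only on the double coset $A^YhA^X$.

The coordinates outside $V_s\oplus V_t$ enter the action of $s$ and $t$ only as an additional source. So the relation between $s$ and $t$ is a condition on $\Lambda_s,\Lambda_t,G_{st},G_{ts}$ alone. It follows that the following operations produce systems.

1) Direct sums, restriction to $A_X$, and substitution of indeterminates for indeterminates.

2) Extension from $A_X$ to $A$ by zero modules. This uses that the labels are even. In particular there is a system of rank one concentrated at $s$, which we call a {\it line}.

3) {\it Bending}: if $Z\in{\rm GL}(V_s)$ commutes with $\Lambda_s$, replace $G_{su},G_{us}$ by $ZG_{su},G_{us}Z^{-1}$ for some of the neighbours $u$ of $s$.

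Let $s,t$ be neighbours. Put $\theta=2\pi/m_{st}$ if $m_{st}<\infty$, and $\theta=1$ otherwise. Put $\gamma=2\cos\theta$. The {\it basic system} of the ordered pair $(s,t)$ has $V_s,V_t$ of rank one and
$$
\Lambda_s=\mu^2,\quad \Lambda_t=\nu^2,\quad G_{st}=1,\quad G_{ts}=c:=\gamma\mu\nu-\mu^2-\nu^2 .
$$
The matrices $\rho(st)$ and $\rho(ts)$ have the distinct eigenvalues $\mu\nu\exp(\pm\theta\sqrt{-1})$, so the linear parts satisfy the Artin relation. The matrix
$$
\Gamma=\begin{pmatrix}\mu^2-1&1\\ c&\nu^2-1\end{pmatrix},\qquad \det\Gamma=\delta:=\mu^2\nu^2-\gamma\mu\nu+1,
$$
is invertible over the field of fractions, and $-\Gamma^{-1}f$ is a common fixed point of $s$ and $t$. So this is indeed a system.

\subsection{Probes}
A {\it probe at $s$} is a system together with $p\in V_s$ and $p^*\in V_s^*$ such that
$$
p^*\Lambda_s=\mu^2p^*,\qquad \Lambda_sp=\mu'^2p,\qquad p^*p=0.
$$
Here $\mu,\mu'$ are indeterminates, either equal ({\it type 0}) or distinct ({\it type 1}). The remaining indeterminates $\xi$ are called {\it private}.

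Put $K=\C(\mu)$. For a probe $P$, let $\B_P$ be its coefficient ring with all non-zero polynomials in $\mu$ and all non-zero polynomials in $\mu'$ inverted. It is a $K$-bimodule: $K$ acts through $\mu$ on the left and through $\mu'$ on the right. For a finite list of probes put $\B=\bigoplus_P\B_P$.

For a column $v=(v_1,v_2)\in K^2$, denote by $[v]$ the point $v_1(\mu')p\in V$, taken with the source $v_2(\mu')p$. If $\alpha=h[v]$, put
$$
T(h)v=\Big(p^*\alpha_s,\ p^*\sum_{t\ne s}G_{st}\alpha_t\Big).
$$
Doing this in every probe of the list, we obtain $T(h)\in\Mat_2(\B)$.

Let $u$ be a column with $n$ entries in a left $K$-space. Its {\it span} $\spn(u)\subset K^n$ is the common kernel of all rows $w$ over $K$ with $wu=0$. Equivalently, it is spanned by the coefficients of $u$ in a basis of that space.

We use the following notation, in which $\lambda=\mu^2$ and $[k]=(\lambda^k-1)/(\lambda-1)$:
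$$
\Theta=\begin{pmatrix}\lambda&1\\0&1\end{pmatrix},\quad
\pi=\begin{pmatrix}1\\1-\lambda\end{pmatrix},\quad
\ve=\begin{pmatrix}0\\1\end{pmatrix},\quad
\ve_k=\Theta^k\ve=\begin{pmatrix}[k]\\1\end{pmatrix},\quad e=(1,0).
$$
Then $\Theta\pi=\pi$ and $T(s^khs^l)=\Theta^kT(h)\Theta^l$. The row $eT(h)$ depends only on $A^sh$. For $v\in\{\ve,\pi\}$ the point $[v]$ is fixed by the subgroup $I_v$, where
$$
I_\ve=A^s,\qquad I_\pi=\gp{s}A_{C(s)} .
$$
The main work is to prove the following statement.

\begin{prop}\label{ind}
For every $x\in S$ there is a finite list of probes at $x$ such that the following holds for all $h\in A$ and $v\in\{\ve,\pi\}$.

{\rm (I)} If $h\notin\gp{x}I_v$, then $\spn(T(h)v)$ contains $\pi$, or contains $\ve_k$ for some $k$ with $h\in x^kA^x\gp{x}I_v$.

{\rm (II)} If $y\neq x$ and the $V_y$-coordinate of $h[v]$ vanishes in every probe, then $h\in A^yI_v$.
\end{prop}

Both properties persist when the list is enlarged.

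\begin{lemma}\label{cosets}
Suppose that Proposition \ref{ind} holds for all the groups $A_R$, $R\subset S$. Then $A$ has a system in which, for all $X,Y\subset S$,
\begin{equation}\label{III}
M_{YX}(h)=0\quad\Longleftrightarrow\quad h\in A^YA^X .
\end{equation}
\end{lemma}

\begin{proof}
Take the direct sum of a line at each generator and of the systems of all these probes, extended by zero. Only the implication from left to right needs proof.

Let $h\in B=A_R$, $x,y\in R$ and $M_{yx}(h)=0$. We claim that $h\in B^yB^x$. For $y\neq x$ this is (II). For $y=x$ we have $eT(h)\ve=0$, so $h\in B^x\gp{x}B^x$ by (I). The line at $x$ shows that the exponent sum of $x$ in $h$ is zero, so $h\in B^x$.

For $X,Y\subset R$ we show that $M_{YX}(h)=0$ implies $h\in B^YB^X$, by induction on $|R|$. We may assume that $X$ and $Y$ are non-empty. Let first $X=\{x\}$. If $x\in Y$, the claim applies. Otherwise take $y\in Y$, write $h\in h_1B^x$ with $h_1\in B^y$, and apply induction to $h_1$. For general $X$, take $x\in X$, write $h\in B^Yh_2$ with $h_2\in B^x$, and apply induction to $h_2$.
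\end{proof}

\section{Dihedral Artin groups}

Let $D=A_{\{s,t\}}$, where $s,t$ are neighbours, and consider the basic system of $(s,t)$. Then $\rho(s)=\Theta$ and $e\rho(t)=e$. The matrix $\rho(t)$ fixes the column
$$
\omega=(\nu^2-1,-c)=(\nu^2-1)\pi+\delta\ve .
$$

\begin{lemma}\label{degree}
Let $h\in D$, and let $w$ be a row over $K$ with $w\pi\neq0$.

{\rm (a)} If $w\rho(h)\pi=w\pi$, then $h\in\gp s\gp t\gp s$.

{\rm (b)} If $w\rho(h)\omega=(\nu^2-1)w\pi+\kappa\delta$ with $\kappa\in K$, then $h\in\gp s\gp t\gp s\gp t$.
\end{lemma}

\begin{proof}
Put $a=st$ and $q=m_{st}/2$; if $q=\infty$, read $q\Z$ as $\{0\}$. The powers $a^n$, $n\in q\Z$, are central. So $h$ has the form $a^ns^i$ with $n\in q\Z$ (we then put $r=0$), or the form
$$
h=s^{i_0}a^{n_1}s^{i_1}\cdots a^{n_r}s^{i_r},\qquad r\geq1,\quad n_j\notin q\Z,\quad i_1,\dots,i_{r-1}\neq0 .
$$
In the second case put $n=\sum n_j$.

All degrees below are taken in $\nu$. The coefficients of $\nu^2$ and $\nu^0$ in $\rho(a)$ are $-\lambda\ve_1e\Theta^{-1}$ and $-\lambda\ve_0e$. In $\omega$ they are $\ve_1$ and $\lambda\ve_{-1}$. By the Cayley--Hamilton theorem,
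$$
\rho(a^j)=\frac{\sin j\theta}{\sin\theta}(\mu\nu)^{j-1}\rho(a)-\frac{\sin(j-1)\theta}{\sin\theta}(\mu\nu)^j .
$$
Since $e\ve_i=[i]\neq0$ for $i\neq0$, we get for $r\geq1$ the following extreme possible terms, up to non-zero factors from $K$:
\begin{equation}\label{ext}
\begin{array}{lll}
w\rho(h)\pi:\quad& (w\ve_{i_0+1})\,\nu^{n+r},\quad& (w\ve_{i_0})\,\nu^{n-r};\\[2pt]
w\rho(h)\omega:& (w\ve_{i_0+1})[i_r]\,\nu^{n+r+2},\quad& (w\ve_{i_0})[i_r-1]\,\nu^{n-r}.
\end{array}
\end{equation}

We use two moves, each of which raises $n$ by one:
$$
t\cdot a^{n_1}\cdots=s^{-1}a^{n_1+1}\cdots,\qquad \cdots a^{n_r}s\cdot t=\cdots a^{n_r+1}.
$$
The left move changes $i_0=0$ to $i_0=-1$, and the right move changes $i_r=1$ to $i_r=0$. If $r$ is minimal in a coset or double coset of $\gp t$, then the moves inside it and their inverses cannot produce an exponent $n_j\in q\Z$, since $r$ would drop.

If $w\ve_l=0$ for some $l$, then $w$ is proportional to $e\Theta^{-l}$, and we replace $h$ by $s^{-l}h$. So we may assume that either $w$ annihilates no $\ve_l$, or $w=e$.

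(a) In the first situation (\ref{ext}) gives $r=0$. If $w=e$, replace $h$ by an element of $\gp th$ with minimal $r$. If $r\geq1$, we can arrange that $i_0\neq-1$. Then the top degree is $n+r$. The bottom degree, found after at most one move, is at most $n+1-r$. This is impossible for a constant. So $r=0$ and $w\rho(h)\pi=\pm(\mu\nu)^nw\pi$, whence $n=0$.

(b) The polynomial $F=w\rho(h)\omega$ is non-zero and all its exponents lie in $[0,2]$. Replace $h$ by an element with minimal $r$ in $h\gp t$, or in $\gp th\gp t$ if $w=e$.

Suppose that $r\geq1$. Arrange that $i_r\neq0$, and that $i_0\neq-1$ if $w=e$. The top degree of $F$ is $n+r+2$. The bottom degree is $n-r+j$, where $j\leq2$ is the number of moves needed to make the last term in (\ref{ext}) non-zero. This forces $r=1$, $j=2$, $n=-1$. But then the first move produces the exponent $0$, a contradiction.

So $h=a^ns^i$ with $n\in q\Z$, and
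$$
F=\pm(\mu\nu)^n\big((\nu^2-1)w\pi+(w\ve_i)\delta\big).
$$
If $n=0$, we are done. Otherwise $q=2$, $\gamma=0$ and $n=\pm2$, so that $h=s^{i\pm1}(tst)^{\pm1}$. This finishes the first situation. If $w=e$, the bracket equals $\nu^2-1+[i](\lambda\nu^2+1)$. It must be constant for $n=2$ and a multiple of $\nu^2$ for $n=-2$. Hence $i=\mp1$ and $h\in\gp t\gp s\gp t$, as required.
\end{proof}

For $u=(u_1,u_2)\in K^2$, let $E_{st}(h)u$ be the image under $h$ of the point $(0,u_1(\nu))$ of the basic system, taken with the source $(0,u_2(\nu))$. Here $K$ acts through $\mu$ on the left and through $\nu$ on the right. We have $E_{st}(s^kht^l)=\Theta^kE_{st}(h)\Theta^l$. Put $[j]_\nu=(\nu^{2j}-1)/(\nu^2-1)$.

\begin{lemma}\label{dih}
{\rm (a)} The span of $E_{st}(h)\ve$ contains $\pi$, unless $h=s^kt^js^i$. In that case $E_{st}(h)\ve=[j]_\nu\ve_k$.

{\rm (b)} The span of $E_{st}(h)\pi$ contains $\pi$, unless $h=s^kt^j$. In that case $E_{st}(h)\pi=\ve_k$.

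{\rm (c)} The group $D$ has a probe at $s$ with property {\rm (I)}.
\end{lemma}

\begin{proof}
For (c), add to the basic system a line at $s$ with eigenvalue $\mu^2$, and take $p=(1,1)$, $p^*=(1,-1)$. Write $E=E_{st}$. The equalities $\Gamma\omega=(\delta,0)$ and $\Gamma\pi=(0,-\delta)$ give the fixed points of the affine actions. From them we find
\begin{align*}
E(h)\ve&=\delta^{-1}(\pi-\rho(h)\pi),& T(h)\pi&=c\,E(h)\ve,\\
E(h)\pi&=\delta^{-1}(\rho(h)\omega-(\nu^2-1)\pi),& T(h)\ve&=E(h)\pi-\ve_n,
\end{align*}
where $n$ is the exponent sum of $s$ in $h$.

A span fails to contain $\pi$ exactly when the column is annihilated by a row $w$ with $w\pi\neq0$. So Lemma \ref{degree}(a) gives (a), and gives (c) for $v=\pi$.

If such a row annihilates $E(h)\pi$ or $T(h)\ve$, then $h=s^kt^js^it^l$ by Lemma \ref{degree}(b). Directly from (\ref{act}),
$$
T(h)\ve=c[j]_\nu[i]\,\ve_k,\qquad E(h)\pi=\ve_{k+i}+c[j]_\nu[i]\,\ve_k .
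$$
The first formula gives (c) for $v=\ve$. If $i,j\neq0$, the second column has span $K^2$, because $c[j]_\nu\notin K$. This gives (b).
\end{proof}

\section{Products of $2\times2$ matrices}

We will need long products of matrices $T(h)$ to be non-zero. This would be easy if every factor had its own private variables. We show here that three copies of the variables are enough for products of any length.

\subsection{Generic substitutions}
Fix a finite list of probes. Take indeterminates $\mu_1,\dots,\mu_4$ and three copies $\xi^1,\xi^2,\xi^3$ of the private variables. Let $J$ be a free module with a basis ${\bf e}_a$, $a\in\{1,2,3,4\}\times\{1,2\}$. For $a=(k,l)$ put $\mu_a=\mu_k$, and let $\mu\in K$ act on $J$ as ${\rm diag}(\mu_a)$.

For each probe $P$ and $q=1,2,3$, let $Y^{P,q}$ be an $8\times8$ matrix of new indeterminates. If $P$ has type 0, we replace by zero the entries $Y^{P,q}_{ab}$ with $\mu_a\neq\mu_b$. For $m=(m_P)\in\B$ define a matrix $\widehat m$ by
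$$
\widehat m_{ab}=\sum_{P,q}Y^{P,q}_{ab}\,m_P(\mu_a,\mu_b,\xi^q).
$$
The map $m\mapsto\widehat m$ is an injective homomorphism of $K$-bimodules. Define in the same way a $3\times3$ matrix $\check m$, using only the indices $(1,1),(2,1),(3,1)$ and $q=1,2$.

\begin{lemma}\label{domain}
The algebra generated by $K$ and the matrices $\widehat m$ has no zero divisors.
\end{lemma}

\begin{proof}
Let $L=\C(\xi^1,\xi^2,\xi^3,\mu_1,\dots,\mu_4,\eta_1,\dots,\eta_8)$, and let $\sigma$ permute cyclically the $\mu_i$ and the $\eta_i$. The skew field of fractions $\mathcal D$ of the twisted polynomial ring $L[z;\sigma]$ has degree $8$ over its centre $F$. Identify $\mathcal D\otimes_F\overline F$ with $\Mat_8(\overline F)$ so that $\mu_1\in\mathcal D$ becomes ${\rm diag}(\mu_a)$.

Let $Y^{P,q}$ range over $\mathcal D$ for type 1, and over the centralizer of $\mu_1$ in $\mathcal D$ for type 0. These {\it $\mathcal D$-points} are Zariski dense among all values of the $Y^{P,q}$. At a $\mathcal D$-point $\widehat m$ lies in $\mathcal D$, because it is an $F$-linear combination of terms $\varphi(\mu_1)Y^{P,q}\psi(\mu_1)$. So a non-zero element of our algebra takes an invertible value at some $\mathcal D$-point. Hence its determinant is non-zero.
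\end{proof}

\begin{lemma}\label{inv}
Suppose that $T\in\Mat_2(\B)$ is annihilated by no non-zero row over $K$ and by no non-zero column over $K$. Then the $6\times6$ matrix $\check T$ has non-zero determinant.
\end{lemma}

\begin{proof}
Construct as above a skew field $\mathcal D$ of degree $3$, by permuting $\mu_1,\mu_2,\mu_3$ cyclically. Suppose that $\det\check T=0$. The values of $\check T$ at $\mathcal D$-points form an additive group of singular matrices in $\Mat_2(\mathcal D)$. Two matrices of rank one with different images and different kernels have an invertible sum. So all the values have a common left or a common right annihilator. The two cases are symmetric, and we take the first.

By linearity the annihilator kills $\check T$ for all values of the $Y^{P,q}$ over $\overline F$. Substitute matrix units for them. We get an index $a$ and a non-zero row $w\in\overline F^2$ such that
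$$
w\,T_P(\mu_a,\mu_b,\xi^q)=0
$$
for all $P$, $q$ and $b$, where $b$ is replaced by $a$ for type 0.

Let $b,b'$ be the two indices other than $a$. Since $T\ne0$, the equations for $(b,q=1)$ determine the line of $w$, and so do those for $(b',q=2)$. This line is therefore defined over
$$
\C(\mu_a,\mu_b,\xi^1)\cap\C(\mu_a,\mu_{b'},\xi^2)=\C(\mu_a).
$$
So $T$ is annihilated by a non-zero row over $K$, a contradiction.
\end{proof}

\subsection{Non-vanishing of products}

\begin{prop}\label{chain}
Let $T_1,\dots,T_r\in\Mat_2(\B)$ and $v\in K^2$. Put $U_0=Kv$ and $U_j=\sum_{u\in U_{j-1}}\spn(T_ju)$. If a row $w$ over $K$ does not vanish on $U_r$, then $w\widehat T_r\cdots\widehat T_1v\neq0$.
\end{prop}

\begin{proof}
By induction on $j$, the space $U_j$ is the span of $T_j\cdots T_1v$, where the product is taken in the tensor algebra of $\B$ over $K$. So the hypothesis says that $wT_r\cdots T_1v\neq0$ in that algebra. We use induction on $r$. The cases $r\leq1$ are clear.

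Suppose that $T_1v=v'm$ with $v'\in K^2$ and $m\in\B$. Then the product is $(wT_r\cdots T_2v')m$, and we conclude by induction and Lemma \ref{domain}.

Suppose that some $T_j$ with $1<j<r$ is annihilated by a non-zero row or column over $K$. Then $T_j=v'w'T_j$ or $T_j=T_jv'w'$ for a column $v'$ and a row $w'$ over $K$. The product splits into two shorter ones, and we conclude in the same way.

In the remaining case $w\check T_r\cdots\check T_2\neq0$ by Lemma \ref{inv}. This is a pair of $3\times3$ matrices. Choose a position $(a',a)$ at which their entries form a non-zero row $z$. This row does not involve $\mu_4$ or $\xi^3$. Since $\spn(T_1v)=K^2$, there is a probe $P$ with
\begin{equation}\label{entry}
z\cdot(T_1v)_P(\mu_a,\mu_b,\xi^3)\neq0 .
\end{equation}
Here $b=(4,1)$ if $P$ has type 1, and $b=(k,2)$ if $P$ has type 0 and $a=(k,1)$.

Keep the variables $Y$ which occur in the small matrices, put $Y^{P,3}_{ab}=1$, and set all other variables $Y$ equal to zero. Then the row $b$ of every $\widehat m$ is zero, so $Y^{P,3}$ contributes only through the factor $\widehat T_1$. The $(a',b)$ entry of $w\widehat T_r\cdots\widehat T_1v$ becomes (\ref{entry}).
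\end{proof}

\section{Even Artin groups are linear}

We prove Proposition \ref{ind} by induction on $|S|$. Fix $x$, and let $v\in\{\ve,\pi\}$. The subgroup $I_v$ refers to $x$ throughout. The probes that we construct do not depend on $v$.

\subsection{First reductions}
If $x$ has no neighbours, then $A=\gp xI_v$, and both statements are trivial.

If $N(x)=\{s\}$, then (II) for $y=s$ follows from (I). Indeed, if the $V_s$-coordinate of $h[v]$ vanishes, so does the second coordinate of $T(h)v$, while $\pi$ and $\ve_k$ have non-zero second coordinates. If in addition $N(s)=\{x\}$, then $A$ is the direct product of $A_{\{x,s\}}$ and a subgroup of $I_v$, and Lemma \ref{dih}(c) finishes the proof.

Two cases remain. In each we choose a generator $s$ and a partition $N(s)=N_1\sqcup N_2$ into non-empty sets, called {\it sides}.

\smallskip
{\it Case A}: $|N(x)|\geq2$. Take $s=x$ and any partition.

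{\it Case B}: $N(x)=\{s\}$ and $|N(s)|\geq2$. Take $N_1=\{x\}$.

\smallskip\noindent
Write $\bar\imath=3-i$, $C=C(s)$, and
$$
P_i=A_{C\cup N_i\cup\{s\}},\qquad H=A^s,\qquad H_i=A_{C\cup N_i},\qquad Q=\gp sH\gp s .
$$
The induction hypothesis applies to $P_1$, $P_2$ and $H$. In Case B put $D=A_{\{x,s\}}$. Then
$$
P_1=D\times A_C,\qquad I_\ve=P_2=A^x,\qquad I_\pi=H=\gp x\times H_2 .
$$

Put $X_0=\gp sI_v$ in Case A and $X_0=DI_v=P_1I_v$ in Case B. Define
$$
X_r=(P_1\cup P_2\cup Q)X_{r-1},\qquad r\geq1 .
$$
These sets increase, cover $A$, and are invariant under left multiplication by $\gp sA_C$.

\subsection{The bent system}
Let $\mathcal P$ be the following list of probes at $s$.

1) The probes given by Proposition \ref{ind} for $P_1$ and $P_2$, extended by zero.

2) Take a system for $H$ with property (\ref{III}), and denote its matrices $M$ by $M^H$. To each basis vector $\zeta$ of each $V_t$, $t\in N(s)$, attach a basis vector $p_\zeta$ of $V_s$ with eigenvalue $\mu^2$, so that $p_\zeta,\zeta$ form a basic system of $(s,t)$. This is a system for $A$, since on each pair $\{s,t\}$ it is a sum of basic systems and lines. For each pair $\zeta,\zeta'$ include the probe with $p=p_\zeta$ and $p^*=p^*_{\zeta'}$. If $\zeta=\zeta'$, make $p^*p=0$ by adding a line, as in Lemma \ref{dih}(c).

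3) In Case B, the basic system of $(x,s)$, with $p$ the basis vector of $V_s$ and $p^*=0$. It has type 0, and the eigenvalue of $\Lambda_x$ is private.

Apply Section 4 to $\mathcal P$. Let $W$ be the direct sum of the following systems:
\begin{itemize}
\item for each variable $Y^{P,q}_{ab}$, an {\it inner} copy of $P$ with $(\mu,\mu',\xi)=(\mu_a,\mu_b,\xi^q)$;
\item for each $P\in\mathcal P$ and each $b$, a {\it terminal} copy of $P$ with $\mu'=\mu_b$ and all other indeterminates new;
\item in Case B, for each $a$, an {\it initial} copy of the basic system of $(s,x)$ with $\Lambda_s=\mu_a^2$ and a new indeterminate in $\Lambda_x$.
\end{itemize}

Define $\iota:J\to W_s$ by sending ${\bf e}_b$ to the sum of the vectors $p$ of all inner and terminal copies with this index $b$. Define $\chi:W_s\to J$ as the sum of $Y^{P,q}_{ab}{\bf e}_ap^*$ over the inner copies. In Case B add to $\chi$, for each $a$, the $V_s$-coordinate of the $a$-th initial copy times ${\bf e}_a$.

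Then $\chi\iota=0$, and $\iota\chi$ commutes with $\Lambda_s$. Take a new indeterminate $\tau$ and bend $W$ along all $u\in N_2$ by
$$
Z=1+\tau\iota\chi,\qquad Z^{-1}=1-\tau\iota\chi .
$$

The {\it new probes} at $x$ are defined on the bent system, one for each pair of indices $a,b$. In Case A take $p=\iota{\bf e}_b$ and $p^*={\bf e}_a^*\chi$. In Case B let $p$ be the basis vector of $V_x$ in the $b$-th initial copy, and let $p^*$ be the $V_x$-coordinate in the $a$-th terminal copy of the probe 3). In Case B we also add the probe of Lemma \ref{dih}(c) for $D$ at $x$. We denote the matrices $T$ of the new list by $T'$, and will show that this list satisfies (I) and (II).

\subsection{Leading terms}
To a factor $h$ from $P_1$, $P_2$ or $Q$ we attach a matrix ${\bf T}(h)$ over the bimodule $\B$ of $\mathcal P$. It acts on pairs $(u_1,u_2)\in K^2\oplus K^2$, with one component for each side.

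For $h\in P_i$, the component $i$ of ${\bf T}(h)(u_1,u_2)$ is $T(h)u_{\bar\imath}$, and the other component is zero. For $h\in H$, the component $j$ is
\begin{equation}\label{TH}
\sum_{i=1,2}\pm\,\ve\cdot p^*G_{sN_j}M_{N_jN_i}(h)G_{N_is}\,p\cdot eu_{\bar\imath}.
\end{equation}
The signs are specified in the proof below and play no role. Finally, ${\bf T}(s^khs^l)=\Theta^k{\bf T}(h)\Theta^l$ for $h\in H$.

Fix $g_0\in X_0$ and factors $h_1,\dots,h_r$, and put $g_j=h_j\cdots h_1g_0$. Define subspaces $U_j\subset K^2\oplus K^2$ by
$$
U_0=\left\{\begin{array}{ll}
K(\Theta^kv,\Theta^kv)&\mbox{in Case A, where } g_0\in s^kI_v,\\
\spn(E_{sx}(d)v)\oplus0&\mbox{in Case B, where } g_0\in dI_v,\ d\in D,
\end{array}\right.
$$
and $U_j=\sum_{u\in U_{j-1}}\spn({\bf T}(h_j)u)$.

We say that $u\in K^2$ {\it feeds the side $i$ at time $j$} if $U_j$ contains a vector whose component $\bar\imath$ is $u$. For $j\geq1$ we also require the other component of that vector to be zero.

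\begin{lemma}\label{lead}
Suppose that $u$ feeds the side $i$ at time $r$.

{\rm (a)} In Case A, if $r\geq1$, then $u\in\spn(T'(g_r)v)$.

{\rm (b)} In Case B, if $i=1$ and $d\in D$, then $\spn(E_{xs}(d)u)\subset\spn(T'(dg_r)v)$.

{\rm (c)} Let $y\neq s$, and suppose that the $V_y$-coordinate of $hg_r[v]$ vanishes in all new probes. If $h\in P_i$, then the $V_y$-coordinate of $h[u]$ vanishes in all probes of $\mathcal P$. If $h\in H$ and $eu\neq0$, then $M^H_{yN_i}(h)=0$.
\end{lemma}

\begin{proof}
Write each factor as a word in the appropriate generators, and follow the point $[v]$ letter by letter. Below, $G$ denotes the maps of $W$ before bending.

Put $\varphi_i=\sum_{t\in N_i}G_{st}\alpha_t$. We keep track of a decomposition $\alpha_s=z_0+z_1+Zz_2$, in which $s$ acts by
$$
z_0\mapsto\Lambda_sz_0+f_s,\qquad z_i\mapsto\Lambda_sz_i+\varphi_i\quad(i=1,2),
$$
and initially $z_1=z_2=0$. The vector $z_0$ stays in the image of $\iota$, and it is zero in Case B. The generators from $N_1$ see $\alpha_s$, and those from $N_2$ see $Z^{-1}\alpha_s$. Thus the side $i$ sees
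$$
\beta_i=z_0+z_1+z_2\pm\tau\iota\chi z_{\bar\imath},
$$
with the sign $+$ for $i=1$ and $-$ for $i=2$. Put $\sigma_i=(\chi z_i,\chi\varphi_i)\in J^2$.

Suppose that at some moment all $z_j$ and all $\alpha_t$, $t\neq s$, have degree at most $n$ in $\tau$. Let $\sigma_i^\circ$ be the coefficient of $\tau^n$ in $\sigma_i$. A letter $s$ keeps this bound and multiplies $\sigma_i$ by $\Theta$.

Apply a word $h$ in the generators of $P_i$. Then $\varphi_{\bar\imath}$ does not change, and $z_{\bar\imath}$ keeps degree at most $n$. The vector $\beta_i$ and the coordinates $\alpha_t$, $t\in C\cup N_i$, move according to the unbent system restricted to $P_i$. The source for this motion is $\pm\tau\iota\chi\varphi_{\bar\imath}$ plus terms of degree at most $n$. So all degrees remain at most $n+1$. The coefficient of $\tau^{n+1}$ is obtained by applying $h$ in the unbent system to the point and source $\pm\iota\sigma^\circ_{\bar\imath}$. Since $\chi\iota=0$, the coefficients of $\tau^{n+1}$ in $\sigma_i$ and $\sigma_{\bar\imath}$ are $\pm\widehat T(h)\sigma^\circ_{\bar\imath}$ and $0$.

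Apply instead a word $h$ in the generators of $H$. Then the $z_j$ do not change, and the other coordinates move with the source $\sum_iG_{N_is}\beta_i$ plus a term of degree $0$. Again the degrees are at most $n+1$. The coefficient of $\tau^{n+1}$ in these coordinates is $M(h)\sum_i\pm G_{N_is}\iota e\sigma^\circ_{\bar\imath}$. This gives (\ref{TH}).

In Case B we start after $g_0$ with $n=0$ and $(\sigma_1,\sigma_2)=(E_{sx}(d)v,0){\bf e}_b$, where $g_0\in dI_v$. In Case A the first factor is computed in the same way, with $z_0$ in place of $\pm\tau\iota\chi z_{\bar\imath}$. All its signs are $+$, and it leaves the degree equal to $0$. In both cases, after $g_r$ the coefficient of $(\sigma_1,\sigma_2)$ at the highest allowed power of $\tau$ is
\begin{equation}\label{top}
\pm\widehat{\bf T}(h_r)\cdots\widehat{\bf T}(h_1)\,u^0{\bf e}_b .
\end{equation}
Here $\spn(u^0)=U_0$. In Case B the column $u^0$ involves one indeterminate that does not occur in the matrices $\widehat{\bf T}$.

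The columns of each ${\bf T}(h_j)$ have their spans in one plane of $K^4$, namely a side or the plane $K\ve_k\oplus K\ve_k$. Choosing bases in these planes, we can apply Proposition \ref{chain} to each coefficient of $u^0$. We conclude:

\smallskip
$(*)$ {\it a row over $K$ which annihilates {\rm(\ref{top})} for all $b$ vanishes on $U_r$.}

\smallskip
In Case A the entries of $T'(g_r)v$ are the coordinates of $\sigma_1+\sigma_2$. So (a) follows from $(*)$.

For (b) and (c), apply one more factor, $d$ or $h$, and look at the leading coefficient in the terminal copies. As shown above, in the $a$-th terminal copy of $P$ it is obtained by applying that factor in $P$ to the $a$-th coordinate of (\ref{top}).

Suppose that a given linear form in the result vanishes for all $a$ and $b$. The new indeterminates of the terminal copies do not occur in (\ref{top}). Expanding in them, we get rows over $K$ which annihilate (\ref{top}). By $(*)$, the same form vanishes in $P$ on every input from $U_r$.

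For (b), apply this to the probe 3) and to any row annihilating $T'(dg_r)v$. For (c), apply it to the coordinates of $V_y$. If $h\in H$, use the probes 2) with $\zeta$ on the side $i$; they receive only the component $\bar\imath$ of the input.
\end{proof}

\subsection{Shortest factorizations}

\begin{lemma}\label{short}
Suppose that $r\geq1$ and $g_r\notin X_{r-1}$. Then at each time $j$, $1\leq j\leq r$, each side $i$ satisfies one of the conditions

$(\alpha)$ $\pi$ feeds $i$;

$(\beta)$ $\ve_k$ feeds $i$ for some $k$ with $s^{-k}g_j\in HX_{j-1}$;

$(\gamma)$ $g_j\in P_iX_{j-1}$.

\noindent At least one side satisfies $(\alpha)$ or $(\beta)$. The same holds for $j=0$, with the inclusions in $(\beta)$ and $(\gamma)$ replaced by
\begin{equation}\label{weak}
Hs^{-k}g_j\subset X_j,\qquad P_ig_j\subset X_j,
\end{equation}
respectively.
\end{lemma}

\begin{proof}
We have $g_j\in X_j$ and $g_{j+1}\notin X_j$ for $j<r$. For $j\geq1$ the inclusions in $(\beta)$ and $(\gamma)$ imply (\ref{weak}), and only (\ref{weak}) is used in passing from $j$ to $j+1$.

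Let $j=0$. In Case A both sides satisfy $(\alpha)$ if $v=\pi$, and $(\beta)$ if $v=\ve$. In Case B the side 1 satisfies $(\gamma)$. By Lemma \ref{dih}, the side 2 satisfies $(\alpha)$, or $\ve_k$ feeds it and $g_0\in s^k\gp xI_v$, or $v=\ve$ and $g_0\in P_2$. The second possibility gives $(\beta)$, since $H\gp xI_v=\gp xI_v$. The third would give $g_1\in X_0$.

{\it Let $h_{j+1}\in P_i$.} At time $j+1$ the side $i$ satisfies $(\gamma)$. At time $j$ it does not, because $g_{j+1}\notin X_j$. Put
\begin{equation}\label{shift}
(h,g,u,I)=\left\{\begin{array}{ll}
(h_{j+1},\ g_j,\ \pi,\ \gp sA_C)&\mbox{in case }(\alpha),\\
(h_{j+1}s^l,\ s^{-l}g_j,\ \ve,\ H_i)&\mbox{in case $(\beta)$ with $\ve_l$.}
\end{array}\right.
\end{equation}
Then $g_{j+1}=hg$ and $Ig\subset X_j$, so $h\notin\gp sI$. Apply (I) for the group $P_i$ at $s$ to $T(h)u$. Either $\pi$ feeds $\bar\imath$ at time $j+1$, or $\ve_k$ does and
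$$
s^{-k}g_{j+1}\in H_i\gp sIg\subset HX_j .
$$
So the side $\bar\imath$ satisfies $(\alpha)$ or $(\beta)$.

{\it Let $h_{j+1}\in Q$.} Moving a power of $s$ into $g_j$, we may assume that $h_{j+1}=s^kh$ with $h\in H$. Call a side {\it open} if it satisfies $(\alpha)$ or $(\beta)$ at time $j$. Condition $(\beta)$ cannot hold with $\ve_0$, since then $g_{j+1}\in X_j$. So every open side is fed by a vector $u$ with $eu\neq0$.

Let $N$ be the union of the open sides. The group $H^N$ is $A_C$, or is $H_i$ for a side $i$ satisfying $(\gamma)$. Hence
\begin{equation}\label{open}
H^Ng_j\subset X_j .
\end{equation}

Suppose that $M^H_{N_{\bar\imath}N}(h)\neq0$. Choose a non-zero entry, in a position $(\zeta',\zeta)$. In the corresponding probe 2), exactly one of the four terms in (\ref{TH}) is non-zero on a suitable vector of $U_j$. So $\ve_k$ feeds $i$ at time $j+1$, and $(\beta)$ holds.

Suppose that $M^H_{N_{\bar\imath}N}(h)=0$. Then $h\in H_iH^N$ by (\ref{III}), and (\ref{open}) gives $(\gamma)$.

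The second alternative cannot occur for both sides. Otherwise (\ref{III}) with $Y=N(s)$ would give $h\in A_CH^N$, and so $g_{j+1}\in X_j$.
\end{proof}

\subsection{Proof of Proposition \ref{ind}}
{\it Property {\rm(I)} in Case A.} Let $h\notin X_0$. Apply Lemmas \ref{short} and \ref{lead}(a) to a shortest factorization of $h$. The span of $T'(h)v$ contains $\pi$ or some $\ve_k$. If it does not contain $\pi$, it equals $K\ve_k$. Then $eT'(h')v=0$ for all $h'\in Hs^{-k}h$.

Choose $h'$ in this coset lying in $X_r$ with $r$ minimal, and suppose that $r\geq1$. The same two lemmas show that $(\alpha)$ fails at time $r$, and that $(\beta)$ holds with $\ve_0$. So $h'\in HX_{r-1}$, contrary to minimality. Thus $r=0$ and $h\in s^kH\gp sI_v$.

\smallskip
{\it Property {\rm(I)} in Case B.} Define the {\it level} of $h$ as the least $r$ with $h\in DX_r=P_1X_r$. The set $\gp xI_v$ is invariant under left multiplication by $H=\gp x\times H_2$. Also $T'(h'h)=\Theta^nT'(h)$ for $h'\in x^nH_2$.

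Let $h\notin\gp xI_v$ have the least level $r$ in its coset $Hh$. We claim that $\spn(T'(h)v)$ contains $\pi$, or contains $\ve_k$ for some $k$ with
\begin{equation}\label{drop}
x^{-k}h\in A^xDX_{r-1}\quad(r\geq1),\qquad x^{-k}h\in A^x\gp xI_v\quad(r=0).
\end{equation}

For $r=0$ this is Lemma \ref{dih}(c). For $r\geq1$ write $h=dg_r$ with $d\in D$. Since $g_r\notin P_1X_{r-1}$, the side 1 satisfies $(\alpha)$ or $(\beta)$ at time $r$. Assume that the span does not contain $\pi$, and use Lemmas \ref{lead}(b) and \ref{dih}.

In case $(\alpha)$ we get $d=x^ks^j$, and the span contains $\ve_k$. Then $x^{-k}h\in X_r$. This gives (\ref{drop}), because $P_1$, $P_2$ and $Q$ all lie in $A^xD$.

In case $(\beta)$ with $\ve_l$ we get $ds^l=x^ks^jx^i$, so $h\in x^ks^jHX_{r-1}$. Here $j\neq0$, because the level of $h$ is least in $Hh$. So the span contains $\ve_k$, and (\ref{drop}) holds. The claim is proved.

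Now let $h\notin\gp xI_v$ be arbitrary. By the claim, applied in the coset $Hh$, the span of $T'(h)v$ contains $\pi$ or some $\ve_k$. If it does not contain $\pi$, then $eT'(h')v=0$ for all $h'\in A^xx^{-k}h$. We must show that this coset meets $\gp xI_v$.

If it does not, take in it an element $h'$ of least level. Its level is also least in $Hh'$, since $H_2\subset A^x$ and multiplication by $x$ preserves levels. For $h'$ the claim can only hold with $\ve_0$. Then (\ref{drop}) gives an element of the coset which has smaller level or lies in $\gp xI_v$, a contradiction.

\smallskip
{\it Property {\rm(II)}.} By the first reductions we may assume that $y\neq s$. The hypothesis depends only on the coset $A^yh$. Choose in it an element $g_r\in X_r$ with $r$ minimal. If $r=0$, we are done, since $X_0\subset A^yI_v$. Let $r\geq1$, and use Lemma \ref{short} at time $j=r-1$.

If $h_r\in P_i$, define $(h,g,u,I)$ by (\ref{shift}). By Lemma \ref{lead}(c), the $V_y$-coordinate of $h[u]$ vanishes in all probes of $\mathcal P$. So $h\in A^yI$. This is (II) for $P_i$ if $y\in P_i$, and is trivial otherwise. Hence $g_r\in A^yX_{r-1}$.

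If $h_r\in Q$, write $h_r=s^kh$ with $h\in H$ and define $N$ as in the proof of Lemma \ref{short}. By Lemma \ref{lead}(c), $M^H_{yN}(h)=0$, so $h\in H^yH^N$. By (\ref{open}), again $g_r\in A^yX_{r-1}$.

Both conclusions contradict the choice of $r$. \qed

\subsection{The main theorem}

\begin{theorem}\label{main}
Every finitely generated even Artin group embeds in ${\rm GL}_n(\C)$ for some $n$.
\end{theorem}

\begin{proof}
By Proposition \ref{ind} and Lemma \ref{cosets}, the group $A$ has a system with property (\ref{III}). Taking $X=Y=S$, we see that $M(h)=0$ only for $h=1$. So the representation
$$
h\longmapsto\begin{pmatrix}\rho(h)&M(h)\\0&1\end{pmatrix}
$$
is faithful. Its entries lie in a finitely generated field of characteristic zero, and such a field embeds in $\C$.
\end{proof}

\begin{cor}
A finitely generated even Artin group is residually finite, is virtually residually $p$ for all but finitely many primes $p$, and satisfies the Tits alternative. It contains no poison group.
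\end{cor}

\begin{proof}
The first three properties hold for finitely generated subgroups of ${\rm GL}_n(\C)$ by the theorems of Mal'cev, Platonov and Tits (see \cite{We}). The last one follows from \cite{FP}.
\end{proof}

\section{Questions}

\begin{enumerate}
\item Is every finitely generated even Artin group linear over $\Z$?

\item The dimension of our representation grows very fast with $|S|$. Is there a faithful representation whose dimension is polynomial in $|S|$?

\item For an odd label the two generators are conjugate. The basic system then has no private variable, and extension by zero is not available. Does Proposition \ref{ind} have an analogue when odd labels $m\geq5$ are allowed?
\end{enumerate}

\end{document}
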